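# Mixed functors, the Krull filtration of $\mathcal F_{quad}$, and the strong artinian conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vespa determined the structure of two mixed functors in the category $\mathcal F_{quad}$ over $\mathbb F_2$. We treat all mixed functors over every finite field: $\mathrm{Mix}_{V,D,\eta}$ has Krull dimension $\dim V$ and an explicit finite filtration by critical functors. We classify the simple objects of $\mathcal F_{quad}$, prove Vespa's conjecture about them, and determine every layer of the Krull filtration. The case $D=0$ proves the strong artinian conjecture, that $k[\mathrm{Hom}(k^n,-)]$ has Krull dimension $n$, and Djament's "extremely strong" form of it.

## 1. Introduction

Throughout, $k$ is a finite field with $q$ elements and characteristic $p$. We write $\mathrm{Fun}(\mathcal D)$ for the category of functors from $\mathcal D$ to $k$-vector spaces. *Finite* means of finite length. Let $\mathcal F$ be the category of functors on finite-dimensional $k$-vector spaces, and put $P_V=k[\mathrm{Hom}(V,-)]$.

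Let $\mathcal T$ be Vespa's category of nondegenerate quadratic spaces and classes of cospans [V1], and let $\mathcal F_{quad}=\mathrm{Fun}(\mathcal T)$. Vespa takes $k=\mathbb F_2$. Her definitions apply to any $k$, where "nondegenerate" refers to the polar form $b$. Forgetting the form gives $\iota:\mathcal F\to\mathcal F_{quad}$.

For a possibly degenerate quadratic space $D$, the space $\kappa(iso_D)(H)$ has as basis the isometric embeddings $h:D\to H$. For $\eta\in(V\otimes D)^*$, the *mixed functor*
$$\mathrm{Mix}_{V,D,\eta}\subset\iota(P_V)\otimes\kappa(iso_D)$$
is spanned by the $[f]\otimes[h]$ such that $b(fv,hd)=\eta(v\otimes d)$ for all $v,d$.

The zero object has Krull dimension $-1$. An object has $\mathrm{Kdim}\le n$ if, in every descending chain of subobjects, all but finitely many factors have $\mathrm{Kdim}\le n-1$. Such objects form a Serre subcategory. An object is *$n$-critical* if it has Krull dimension $n$ and all its proper quotients have smaller Krull dimension. Gabriel's Krull filtration is defined by $\mathcal K_{-1}=0$, with $\mathcal K_n/\mathcal K_{n-1}$ the localizing subcategory generated by the simple objects modulo $\mathcal K_{n-1}$.

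### 1.1. Previous results

The main theorem of [V2] concerns $k=\mathbb F_2$, $\dim V=\dim D=1$ and $\eta\neq0$. It says that $\mathrm{Mix}_{\alpha,1}$ is a self-extension of an infinite uniserial functor $\Sigma_{\alpha,1}$, with simple factors $L_\alpha^{d+1}$ for $d\ge0$. In particular, $\Sigma_{\alpha,1}$ is $1$-critical. Vespa conjectured there that every simple object of $\mathcal F_{quad}$ embeds in some $\iota(S)\otimes\kappa(T)$ with $S,T$ simple. In [V3] she classified the simple functors that are nonzero on a plane. I know of no general classification.

For $D=0$ the mixed functor is $\iota(P_V)$, so the general problem contains the structure problem for $\mathcal F$. The following is known there.

* Putman–Sam [PS] and Sam–Snowden [SS1] proved that $P_V$ is noetherian.
* The *strong artinian conjecture* [K3, Conjecture 6.8] predicts that $P_{k^n}$ is noetherian of Krull dimension $n$. Over $\mathbb F_2$, Powell [P1] treated $n=2$. Djament [D2, D3] treated $P_{k^n}\otimes F$ for $n\le3$ and $F$ finite. The conjecture is recorded as open in [Gan, §1] (September 2026).
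* Djament's *extremely strong artinian conjecture* [D1] predicts that his Grassmannian integral functor $\omega_n$ induces an equivalence $\mathcal F^{lf}_{\mathcal Gr,n}\simeq\mathcal K_n(\mathcal F)/\mathcal K_{n-1}(\mathcal F)$. Over $\mathbb F_2$ he proved a weak form [D2], extending Powell's simplicity theorem [P2]. That form uses the filtration by $\tilde\nabla_n$-nilpotence in place of the Krull filtration.

### 1.2. Definitions

A *marked space* is a finite-dimensional vector space $W$ together with:

* a subspace $D_W$ carrying a quadratic form;
* a bilinear map $\beta:W\times D_W\to k$ extending the polar form of $D_W$.

Its *rank* is $\dim W/D_W$. Let $\pi:W\to D_W^*$ be the map given by $\beta$, and put $K_W=\ker\pi$. A morphism is a linear map $f:W\to W'$ that restricts to a bijective isometry $D_W\to D_{W'}$ and satisfies $\beta(fw,fd)=\beta(w,d)$. It maps $K_W$ into $K_{W'}$.

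Let $\mathcal C$ be the category of marked spaces for which $\pi$ is surjective. For $W\in\mathcal C$, let $\mathrm{Gr}_n(W)$ be the set of subspaces $D_W\subset B\subset W$ of rank $n$. Each such $B$ is a marked space.

Let $\mathcal C_n$ be the category of pairs $(W,B)$ with $B\in\mathrm{Gr}_n(W)$, whose morphisms are those of $\mathcal C$ satisfying $f(B)=B'$. Thus $\mathcal C_0=\mathcal C$. We call $B$ the *base*, and put
$$U(W,B)=K_W/(K_W\cap B).$$

Adapting Djament's construction, define an exact functor $\omega_n:\mathrm{Fun}(\mathcal C_n)\to\mathrm{Fun}(\mathcal C)$ by
$$\omega_nX(W)=\bigoplus_{B\in \mathrm{Gr}_n(W)}X(W,B).$$
A morphism $f$ acts on the $B$-summand by $X(f)$ if $f|_B$ is injective, and by zero otherwise.

For a marked space $A$ of rank $n$, a $k\mathrm{Aut}(A)$-module $T$, and $S\in\mathcal F$, put
$$X_{A,T,S}(W,B)=\big(k[\mathrm{Iso}(A,B)]\otimes_{k\mathrm{Aut}(A)}T\big)\otimes S(U(W,B)),$$
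$$\Omega(A,T,S)=\omega_nX_{A,T,S}.$$

### 1.3. New results

**Theorem A.** There is an equivalence $\mathrm{Fun}(\mathcal C)\simeq\mathcal F_{quad}$. Hence $\mathcal F_{quad}$ is a product of categories indexed by the isometry classes of quadratic spaces $D$. The factor for $D=0$ is $\iota(\mathcal F)$.

We identify the two categories by this equivalence.

**Theorem B.**

1. Every finitely generated object of $\mathcal F_{quad}$ is noetherian of finite Krull dimension.
2. If $A$ has rank $n$ and $T,S$ are simple, then $\Omega(A,T,S)$ is $n$-critical.
3. The functor $\omega_n$ induces an equivalence from the locally finite objects of $\mathrm{Fun}(\mathcal C_n)$ to $\mathcal K_n/\mathcal K_{n-1}$. The simple objects of this quotient are the functors in (2), and each determines $(A,T,S)$ up to isomorphism.

Given $V,D,\eta$, mark $V\oplus D$ by $D$, with $\beta((v,d),d')=\eta(v\otimes d')+b(d,d')$. Let $\mathcal N$ be the set of subspaces $N\subset V\oplus D$ with $N\cap D=0$ and $\beta(N,D)=0$. For $N\in\mathcal N$, the quotient $A_N=(V\oplus D)/N$ is a marked space of rank $\dim V-\dim N$.

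**Theorem C.**

1. The functor $\mathrm{Mix}_{V,D,\eta}$ is noetherian of Krull dimension exactly $\dim V$.
2. It has a finite filtration whose factors are the critical functors $\Omega(A_N,T,k)$, for $N\in\mathcal N$ and $T$ simple. The pair $(N,T)$ contributes $[k\mathrm{Aut}(A_N):T]$ factors.
3. Let $r$ be the dimension of the radical of the polar form of $D$. All composition factors have the form $\Omega(D,T,S)$, and their multiplicities are
$$[\mathrm{Mix}_{V,D,\eta}:\Omega(D,T,S)]=q^{r\dim V}\,[kO(D):T]\,[P_V:S].$$

Section 6.2 recovers the main theorem of [V2]. It also shows that a finite filtration with uniserial factors is impossible when $\dim V\ge2$.

**Theorem D.** The simple objects of $\mathcal F_{quad}$ are, without repetition, the $\Omega(D,T,S)$. Here $D$ is a quadratic space, $T$ is a simple $kO(D)$-module and $S\in\mathcal F$ is simple, all up to isomorphism. Each embeds in some $\iota(S')\otimes\kappa(T')$ with $S',T'$ simple, where $\kappa(T')=\kappa(iso_D)\otimes_{kO(D)}T'$. Thus Vespa's conjecture holds.

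**Corollary E.** The strong and the extremely strong artinian conjectures hold over every finite field. Moreover, for every nonzero finitely generated $F\in\mathcal F$ there is $H_F\in\mathbb Q[x,y]$ such that
$$\dim F(k^d)=H_F(d,q^d)\quad(d\ge0),\qquad \mathrm{Kdim}\,F=\deg_yH_F .$$

### 1.4. Results used

Besides Witt's extension theorem and general facts on abelian categories, we use the following.

**Cohen's theorem** ([C]; [HS, Theorem 1.1]). For fixed $c$, the ideals of $k[x_{ij}:1\le i\le c,\ j\in\mathbb N]$ that are stable under permutations of the index $j$ satisfy the ascending chain condition.

**Finite functors in $\mathcal F$** [K1, K2].

* A functor is finite if and only if it is polynomial with finite-dimensional values. For such $S$, $\dim S(k^d)$ is a polynomial in $d\ge0$. Composites of finite functors are finite.
* Simple functors $S$ correspond bijectively to pairs $(d,S_0)$ with $S_0$ a simple $kGL_d(k)$-module. Here $d$ is least with $S(k^d)\ne0$, and $S_0=S(k^d)$. Every nonzero value $S(U)$ is an absolutely simple $k[\mathrm{End}(U)]$-module.

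The idea of obtaining an Artin–Rees lemma by applying Cohen's theorem to a Rees algebra appears in [SS2, §6]. Section 3 extends results of [D1] from the case $D=0$. Section 4 extends the idempotent method of [V1, V3]. The main new step is Lemma 5.2. We do not assume the noetherianity theorem of [PS, SS1].

## 2. A uniform Artin–Rees lemma

Fix a finite-dimensional space $E$. For a vector space $U$, let $R(U)=k[\mathrm{Hom}(E,U)]$ be the group algebra of the additive group $\mathrm{Hom}(E,U)$. For a subspace $Z\subset E$, let $I_Z$ be the ideal generated by the elements $[a]-1$ with $a|_Z=0$.

This ideal is already generated by the $[\varphi\otimes u]-1$ with $\varphi\in(E/Z)^*$ and $u$ in a basis of $U$. We have
$$I_E=0,\qquad I_Z+I_{Z'}=I_{Z\cap Z'}.$$
Call an ideal *standard* if it is built from the $I_Z$ by sums and products. Standard ideals are functorial in $U$.

**Lemma 2.1.** Let $\mathfrak c$ be standard, and let $Z_1,\dots,Z_m$ be subspaces of $E$, with repetitions allowed. There is an integer $t$ such that, for every finite-dimensional $U$,
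$$\bigcap_{j}(I_{Z_j}^t+\mathfrak c)\subset I_{Z_1}\cdots I_{Z_m}+\mathfrak c\quad\text{in }R(U).$$

*Proof.* Let $U_\infty$ have basis $e_1,e_2,\dots$. Every finite-dimensional $U$ is a retract of $U_\infty$. By functoriality it suffices to treat $U_\infty$.

Work in $\bar R=R(U_\infty)/\mathfrak c$, on which permutations of the $e_j$ act. Let $I$ be the image of some $I_Z$, and let $\mathfrak b$ be an invariant ideal. The Rees algebra $\bigoplus_r I^rx^r$ is generated over $k$ by
$$[\varphi\otimes e_j]\quad(\varphi\in E^*),\qquad([\varphi\otimes e_j]-1)x\quad(\varphi\in(E/Z)^*),$$
for $j\in\mathbb N$. Since $E^*$ is a finite set, this algebra is an equivariant quotient of a ring in Cohen's theorem.

Its invariant homogeneous ideal $\bigoplus_r(I^r\cap\mathfrak b)x^r$ is therefore generated in degrees at most some $r_0$. Hence
$$I^{r_0+1}\cap\mathfrak b=\sum_{r\le r_0}I^{r_0+1-r}(I^r\cap \mathfrak b)\subset I\mathfrak b.$$
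Apply this to the images of $I_{Z_m}$ and $I_{Z_1}\cdots I_{Z_{m-1}}$, and induct on $m$. ∎

For $Y\in\mathcal C$, put $P_Y=k[\mathrm{Hom}_{\mathcal C}(Y,-)]$. If $f:Y\to W$ is a morphism and $a:Y/D_Y\to K_W$ is linear, then $f+a$ is a morphism. Thus $P_Y(W)$ is a free module over
$$R_Y(W)=k[\mathrm{Hom}(Y/D_Y,K_W)],$$
and the module structure is natural in $W$.

For $D_Y\subset Z\subset Y$, write $I_Z$ for the ideal $I_{Z/D_Y}$ of $R_Y$. Each standard ideal $\mathfrak a$ gives a subfunctor $\mathfrak aP_Y$. Finite intersections of ideals commute with extension to a free module, so Lemma 2.1 gives the following.

**Corollary 2.2.** For some $t$, the functor $P_Y/(I_{Z_1}\cdots I_{Z_m}+\mathfrak c)P_Y$ is a subquotient of $\bigoplus_jP_Y/(I_{Z_j}^t+\mathfrak c)P_Y$.

## 3. Finite functors on $\mathcal C_n$

For $Y\in\mathcal C$, regard $Y\oplus k^d$ as an object with the same marked subspace and $\beta(k^d,D_Y)=0$. It has $Y$ as a retract. A morphism $Y\oplus k^d\to W$ consists of a morphism $Y\to W$ and $d$ elements of $K_W$.

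For a marked space $A$, choose a complement $C$ of $\pi(A)$ in $D_A^*$. Put $Y_A=A\oplus C$, where $\pi|_C$ is the inclusion. Then $Y_A\in\mathcal C$ and $U(Y_A\oplus k^d,A)=k^d$.

**Lemma 3.1.**

1. Every pair consisting of an isomorphism $B\to B'$ and a linear map $U(W,B)\to U(W',B')$ is induced by a morphism $(W,B)\to(W',B')$.
2. A morphism is invertible if and only if it is invertible on $U$. Thus every object with base isomorphic to $A$ is isomorphic to some $(Y_A\oplus k^d,A)$.
3. The kernel of $\mathrm{Aut}(W,B)\to\mathrm{Aut}(B)\times GL(U(W,B))$ is a $p$-group.
4. A noninvertible endomorphism factors through an object of smaller dimension.

*Proof.* Write $W=B\oplus U\oplus C$, where $U$ is a complement of $K_W\cap B$ in $K_W$. For (1), use the given map on $B$ and a lift of the given map on $U$ to $K_{W'}$. On $C$, choose a map compatible with $\pi$. This is possible because $W'\to D_{W'}^*$ is onto.

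Every morphism preserves the filtration $B\subset B+K_W\subset W$. Its factors are $B$, $U(W,B)$ and $D_W^*/\pi(B)$. On the last factor the morphism induces an isomorphism determined by its restriction to $B$. This proves (2). It also shows that the kernel in (3) is unipotent.

For (4), the image of an endomorphism contains $B$ and surjects onto $D_W^*$, so it is an object. ∎

For $(Y,Z)\in\mathcal C_n$, put $P_{Y,Z}=k[\mathrm{Hom}_{\mathcal C_n}((Y,Z),-)]$. Two morphisms that agree on $Z$ differ by a map $Y/Z\to K_W$. So $P_{Y,Z}(W,B)$ is free of rank at most $|\mathrm{Aut}(Z)|$ over $k[\mathrm{Hom}(Y/Z,K_W)]$. Let $I$ denote the augmentation ideal of this algebra. It is nilpotent for each $W$, since the group is a finite $p$-group.

Say that $X\in\mathrm{Fun}(\mathcal C_n)$ has *degree $<s$* if
$$\sum_{J\subset\{1,\dots,s\}}(-1)^{|J|}X\Big(f+\sum_{j\in J}a_j\Big)=0\tag{1}$$
for all $f:(W,B)\to(W',B')$ and all $a_1,\dots,a_s\in\mathrm{Hom}(W/B,K_{W'})$. This condition passes to sums and subquotients.

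On $P_{Y,Z}$, the operator in (1) sends $[g]$ to
$$\pm\prod_j([a_jg]-1)\cdot[fg].\tag{2}$$
Thus $P_{Y,Z}/I^sP_{Y,Z}$ has degree $<s$.

**Lemma 3.2.**

1. A functor $X$ is finite if and only if it has finite-dimensional values, has degree $<s$ for some $s$, and is supported on finitely many isomorphism classes of bases. In that case $\dim X(W,B)$ is bounded by a polynomial in $\dim W$.
2. A finitely generated $X$ has a decreasing filtration $(X_t)$ with every $X/X_t$ finite. At each fixed object, $X_t$ vanishes for large $t$.

*Proof.* Suppose $X$ has degree $<s$, with $s\ge1$, and vanishes on $(Y_A\oplus k^{s-1},A)$. Write the identity of $Y_A\oplus k^d$ as the sum $e_0+e_1+\dots+e_d$ of the coordinate projections, with $e_0$ the projection onto $Y_A$.

Then $X(e_0+\sum_{j\in J}e_j)=0$ for every $J\subset\{1,\dots,d\}$. For $|J|<s$ the morphism factors through $Y_A\oplus k^{s-1}$. For larger $J$, use (1) and induction on $|J|$. So $X$ vanishes on all objects with base $A$.

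Applying this to subquotients shows that any $X$ of degree $<s$ has length at most
$$\sum_A\dim X(Y_A\oplus k^{s-1},A).$$
This proves sufficiency in (1). In particular, $P_{Y,Z}/I^tP_{Y,Z}$ is finite.

For (2), write $X$ as a quotient of a finite sum of functors $P_{Y,Z}$. Let $X_t$ be the image of the sum of the $I^tP_{Y,Z}$.

If $X$ is finite, this chain stabilizes, necessarily at zero. So $X$ is a quotient of a finite sum of functors $P_{Y,Z}/I^tP_{Y,Z}$. This proves necessity in (1). It also gives the polynomial bound, because the group $\mathrm{Hom}(Y/Z,K_W)$ has $O(\dim W)$ generators. ∎

**Proposition 3.3.** The simple objects of $\mathrm{Fun}(\mathcal C_n)$ are the $X_{A,T,S}$ with $A$ of rank $n$ and $T,S$ simple. The triple is unique up to isomorphism.

*Proof.* Recall that a nonzero value of a simple functor is a simple module over the endomorphism monoid of the object, and that this module determines the functor.

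Let $T,S$ be simple. By Lemma 3.1(1) and the absolute simplicity of $S(U)$, each nonzero value $T\otimes S(U)$ of $X_{A,T,S}$ is a simple module. Since $S$ is simple, Lemma 3.1(1) also gives a morphism acting nontrivially from any nonzero value to any other. So $X_{A,T,S}$ is simple.

Conversely, a simple $X$ is supported on a single class of bases $A$. Take the least $d$ with $X(Y_A\oplus k^d,A)\ne0$. By Lemma 3.1(4), noninvertible endomorphisms act as zero on this value. The normal $p$-subgroup of Lemma 3.1(3) acts trivially on it.

The value is therefore a simple module for $\mathrm{Aut}(A)\times GL_d(k)$, so it is uniquely of the form $T\otimes S_0$. Let $S$ correspond to $(d,S_0)$. The simple functors $X$ and $X_{A,T,S}$ have the same nonzero module at this object, so they are isomorphic. The construction recovers the triple from $X$. ∎

## 4. Proof of Theorem A

Write $Q$ for quadratic forms.

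**Lemma 4.1.** Morphisms $H\to H'$ in $\mathcal T$ correspond bijectively to pairs $(f,E)$, where $f:H\to H'$ is linear, $E\subset H$ is a subspace, and
$$Q(fe)=Q(e),\qquad b(fv,fe)=b(v,e)\qquad(v\in H,\ e\in E).$$
Composition is given by $(g,E')(f,E)=(gf,E\cap f^{-1}E')$.

*Proof.* Write a cospan as $H\xrightarrow{(f,a)}H'\perp L\leftarrow H'$, and put $E=\ker a$. The equivalence relation defining $\mathcal T$ is generated by isometric embeddings of the middle space. These leave $(f,E)$ unchanged.

The map $(f,a)$ is isometric exactly when $Q\circ a$ equals $Q_f:=Q-Q\circ f$. The displayed conditions say exactly that $Q_f$ descends to $H/E$.

Every quadratic space $Z$ embeds in a nondegenerate one, namely $Z\oplus Z^*$ with the form $Q(z)+\varphi(z)$. So every pair occurs. Two isometric embeddings of $(H/E,Q_f)$ into nondegenerate spaces $L,L'$ become conjugate in $L\perp L'$, by Witt's theorem. So the pair determines the morphism.

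Finally, the pseudo push-out composite of $(f,a)$ and $(g,a')$ is $v\mapsto(gfv,a'fv,av)$. This gives the composition formula. ∎

If $H$ is nondegenerate and $D\subset H$, then $(H,D)$ is an object of $\mathcal C$, with $\beta=b$. Let $\mathcal C'$ be the full subcategory of these objects. A given $D$ embeds in nondegenerate spaces of arbitrarily large dimension. By Lemma 3.1(2) for $n=0$, every object of $\mathcal C$ is therefore a retract of an object of $\mathcal C'$. Hence restriction $\mathrm{Fun}(\mathcal C)\to\mathrm{Fun}(\mathcal C')$ is an equivalence.

For $M\in\mathrm{Fun}(\mathcal C')$, put
$$\Phi M(H)=\bigoplus_{D\subset H}M(H,D).$$
For a morphism $(f,E)$, the map $f$ is injective on $E$, since $H$ is nondegenerate. Let $(f,E)$ act on the $D$-summand by $M(f):M(H,D)\to M(H',fD)$ if $D\subset E$, and by zero otherwise. Lemma 4.1 shows that $\Phi M$ is a functor on $\mathcal T$.

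Conversely, let $F\in\mathcal F_{quad}$. The operators $e_E=F(\mathrm{id},E)$ on $F(H)$ satisfy $e_Ee_{E'}=e_{E\cap E'}$ and $e_H=1$. The simultaneous eigenspace decomposition of these commuting idempotents is $F(H)=\bigoplus_DM(H,D)$, where
$$M(H,D)=\{x: e_Ex=x\text{ if }E\supset D,\ \ e_Ex=0\text{ otherwise}\}.$$

Let $x\in M(H,D)$ and $\tau=(f,E)$. If $D\not\subset E$, then $F(\tau)x=F(\tau)e_Ex=0$. If $D\subset E$, then $F(\tau)x=F(\tau)e_Dx=F(f,D)x$. This element lies in $M(H',fD)$, because
$$(\mathrm{id},E')\,\tau=\tau\,(\mathrm{id},f^{-1}E').$$

Morphisms $(H,D)\to(H',D')$ of $\mathcal C'$ are precisely the pairs $(f,D)$ with $fD=D'$. Thus $M$ is a functor on $\mathcal C'$, and $F\mapsto M$ is inverse to $\Phi$.

The category $\mathcal C$ is a disjoint union according to the isometry class of $D_W$. Its part with $D_W=0$ is the category of vector spaces, and there $\Phi=\iota$. ∎

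The definition of $\Phi$ also shows that, for $F\in\mathcal F$,
$$\iota(F)\otimes\kappa(iso_D)\quad\text{corresponds to}\quad W\mapsto F(W)\otimes k[\mathrm{Iso}(D,D_W)].\tag{3}$$

## 5. Proof of Theorem B

Let $\mathcal A_n$ be the Serre subcategory of $\mathrm{Fun}(\mathcal C)$ generated by the $\omega_mX$ with $m\le n$ and $X$ finite. Put $\mathcal A_{-1}=0$. For an element $y\in M(Y)$, let $\theta_y:P_Y\to M$ be the Yoneda map.

**Lemma 5.1.** For $Z\in\mathrm{Gr}_n(Y)$, the functor $M=P_Y/I_Z^tP_Y$ has a filtration with factors $\omega_0M_0,\dots,\omega_nM_n$, where each $M_m$ is finite. In particular, $M\in\mathcal A_n$ and $P_Y\in\mathcal A_{\operatorname{rank}Y}$.

*Proof.* The space $I_Z^tP_Y(W)$ is spanned by the elements $\prod_{j=1}^t([a_j]-1)\cdot[g]$ with $a_j|_Z=0$. Adding such maps $a_j$ to $g$ does not change $g(Z)$. So $M(W)=\bigoplus_BM(W,B)$, where $M(W,B)$ is spanned by the classes of the $g$ with $g(Z)=B$.

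The summands with $\operatorname{rank}B\le m$ form a subfunctor. The corresponding factor is $\omega_mM_m$, where $M_m(W,B)=M(W,B)$.

The computation (2) shows that $M_m$ has degree $<t$. Its values are finite-dimensional. Only finitely many classes of bases occur, since they have dimension $m+\dim D_Y$. So $M_m$ is finite by Lemma 3.2. For the last assertion take $Z=Y$, so that $I_Z=0$. ∎

Suppose $X\in\mathrm{Fun}(\mathcal C_n)$ has degree $<s$, and let $x\in X(Y,B)\subset\omega_nX(Y)$. Then
$$\theta_x(I_B^sP_Y)=0.\tag{4}$$
Indeed, if $a_j|_B=0$ for all $j$, then the maps $f+\sum_{j\in J}a_j$ all agree on $B$. If they are not injective on $B$, they all kill $x$. Otherwise (1) applies.

**Lemma 5.2.** Let $X\in\mathrm{Fun}(\mathcal C_n)$ be finite, and let $G\subset\omega_nX$ be a subfunctor. There is $X'\subset X$ such that $G\subset\omega_nX'$ and $\omega_nX'/G\in\mathcal A_{n-1}$.

*Proof.* Write each $y\in G(Y)$ as $\sum_{B\in\mathrm{Gr}_n(Y)}y_B$. Let $X'$ be generated by all the components $y_B$, as $Y$ and $y$ vary. Then $G\subset\omega_nX'$.

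Since $X'$ is finite, finitely many components generate it. The same elements generate $\omega_nX'$. So it suffices to show, for one component $y_B$, that the image of
$$\bar\theta_{y_B}:P_Y\to\omega_nX/G$$
lies in $\mathcal A_{n-1}$.

Let $X$ have degree $<s$. Since $y\in G(Y)$, we have
$$\bar\theta_{y_B}=-\sum_{B'\ne B}\bar\theta_{y_{B'}}.$$
By (4), the left side kills $I_B^sP_Y$ and the right side kills $\big(\prod_{B'\ne B}I_{B'}^s\big)P_Y$. The image is therefore a quotient of
$$P_Y\Big/\Big(I_B^s+\prod_{B'\ne B}I_{B'}^s\Big)P_Y.$$
If there is no $B'\ne B$, this is zero.

Otherwise, Corollary 2.2 with $\mathfrak c=I_B^s$ shows that it is a subquotient of a finite sum of functors $P_Y/(I_B^s+I_{B'}^t)P_Y$ with $B'\neq B$. Now
$$I_{B\cap B'}^{s+t}=(I_B+I_{B'})^{s+t}\subset I_B^s+I_{B'}^t,$$
and $B\cap B'$ has rank at most $n-1$. So these functors lie in $\mathcal A_{n-1}$ by Lemma 5.1. ∎

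**Lemma 5.3.**

1. If $M\in\mathcal A_n$ and $Y\in\mathcal C$, then $\dim M(Y\oplus k^d)=O(d^cq^{nd})$ for some $c$.
2. Let $0\neq G\subset\omega_nX$ with $X$ finite. For some $Y$ and all large $d$, we have $\dim G(Y\oplus k^d)\ge q^{nd}/2$. In particular, $G\notin\mathcal A_{n-1}$.

*Proof.* Part (1) follows from Lemma 3.2(1) and the bound $|\mathrm{Gr}_m(Y\oplus k^d)|=O(q^{md})$.

For (2), take $X'$ from Lemma 5.2, and choose $(Y,B)$ with $X'(Y,B)\ne0$. Each of the $q^{nd}$ linear maps $\lambda:B/D_Y\to k^d$ has a graph $B_\lambda\in\mathrm{Gr}_n(Y\oplus k^d)$. Extending $\lambda$ to $Y/D_Y$ shows that $(Y,B)$ is a retract of $(Y\oplus k^d,B_\lambda)$. Hence $\dim\omega_nX'(Y\oplus k^d)\ge q^{nd}$. Now apply (1) to $\omega_nX'/G$. ∎

**Lemma 5.4.** Let $n\ge1$ and $0\ne G\subset\omega_nX$, with $X$ finite. Then $G$ has a descending chain with infinitely many factors outside $\mathcal A_{n-2}$.

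*Proof.* Define a functor on $\mathcal C_{n-1}$ by
$$\widetilde X(W,Z)=\bigoplus_{B\in\mathrm{Gr}_n(W),\ B\supset Z}X(W,B),$$
with morphisms acting as in the definition of $\omega_n$. It is finitely generated: take finitely many generators $x\in X(Y,B)$ of $X$, and place each in $\widetilde X(Y,Z)$ for every $Z\subset B$ of rank $n-1$.

Define $\delta:\omega_nX\to\omega_{n-1}\widetilde X$ by sending $x\in X(W,B)$ to the sum of its copies indexed by the $Z\subset B$ of rank $n-1$. This map is injective. It is also natural. A morphism that is injective on $B$ induces a bijection on these indices $Z$, and any other morphism kills both $x$ and $\delta x$.

Take the filtration $(\widetilde X_t)$ of Lemma 3.2(2), and put $G_t=G\cap\delta^{-1}(\omega_{n-1}\widetilde X_t)$. Then $\bigcap_t G_t=0$ and $G/G_t\in\mathcal A_{n-1}$. By Lemma 5.3(2), every $G_t$ is nonzero.

So infinitely many factors $G_t/G_{t+1}$ are nonzero. Each of these embeds in $\omega_{n-1}(\widetilde X_t/\widetilde X_{t+1})$, and hence lies outside $\mathcal A_{n-2}$ by Lemma 5.3(2). ∎

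**Proposition 5.5.** The objects of $\mathcal A_n$ are exactly the noetherian objects of Krull dimension at most $n$.

*Proof.* We induct on $n$, the case $n=-1$ being trivial.

Let $X\in\mathrm{Fun}(\mathcal C_n)$ be simple. By Lemma 5.2, every proper quotient of $\omega_nX$ lies in $\mathcal A_{n-1}$. By induction, $\omega_nX$ is therefore noetherian with $\mathrm{Kdim}\le n$. This proves one inclusion.

Conversely, let $M$ be noetherian. It is finitely generated, so by Lemma 5.1 it lies in some $\mathcal A_m$. Take $m$ minimal, and suppose $m>n$.

The object $M$ has a finite filtration by subquotients of functors $\omega_jX$, with $j\le m$ and $X$ simple. Some factor $G$ lies outside $\mathcal A_{m-1}$. By Lemma 5.2, it must be a nonzero subfunctor of some $\omega_mX$.

Lemma 5.4 gives a chain in $G$ with infinitely many factors outside $\mathcal A_{m-2}\supset\mathcal A_{n-1}$. By induction, these factors do not have $\mathrm{Kdim}\le n-1$. So $M$ does not have $\mathrm{Kdim}\le n$. ∎

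Theorem B(1) follows from this proposition and Lemma 5.1. Theorem B(2) follows using Proposition 3.3 and Lemmas 5.2 and 5.3(2). For Theorem B(3) we must also control extensions.

**Lemma 5.6.** Every $M\in\mathcal A_n$ is a subquotient of a finite sum of functors $P_Y/I_Z^tP_Y$ with $\operatorname{rank}Z\le n$.

*Proof.* Put $J_Y=\prod I_Z$, the product over all $D_Y\subset Z\subset Y$ of rank at most $n$. Consider the following property of a functor $M$:

$(*)$ For every $Y$, every map $P_Y\to M$ kills $J_Y^sP_Y$ for some $s$.

By (4), the generators of $\mathcal A_n$ satisfy $(*)$. The property passes to subobjects, and to quotients because $P_Y$ is projective. We show that it passes to extensions.

Suppose $M'$ and $M/M'$ satisfy $(*)$, and let $\theta:P_Y\to M$. Choose $s$ with $\theta(J_Y^sP_Y)\subset M'$, and write $J_Y^s=I_{Z_1}\cdots I_{Z_m}$. Put $Y'=Y\oplus k^m$. Each of the finitely many tuples $\varphi\in\prod_j(Y/Z_j)^*$ gives a natural map
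$$\mu_\varphi:P_{Y'}\to P_Y,\qquad[f,u_1,\dots,u_m]\mapsto\prod_j([\varphi_j\otimes u_j]-1)\cdot[f].$$
The images of these maps add up to $J_Y^sP_Y$. Each $\theta\mu_\varphi$ lands in $M'$, so they all kill $J_{Y'}^{s'}P_{Y'}$ for some $s'$.

The projection $\mathrm{pr}:Y'\to Y$ makes $R_Y$ a subalgebra of $R_{Y'}$, and each $\mu_\varphi$ is $R_Y$-linear. If $Z'\subset Y'$ has rank at most $n$, so does $\mathrm{pr}Z'$, and
$$J_Y\subset I_{\mathrm{pr}Z'}\subset I_{Z'}.$$
Hence $J_Y^c\subset J_{Y'}^{s'}$ for some $c$. It follows that $\theta$ kills
$$\sum_\varphi\mu_\varphi(J_Y^cP_{Y'})=J_Y^{c+s}P_Y.$$

Thus every $M\in\mathcal A_n$ satisfies $(*)$. Being finitely generated, it is a quotient of a finite sum of functors $P_Y/J_Y^sP_Y$. Apply Corollary 2.2 with $\mathfrak c=0$. ∎

**Proof of Theorem B(3).** Let $\bar\omega$ be the functor induced by $\omega_n$ from the finite objects of $\mathrm{Fun}(\mathcal C_n)$ to $\mathcal A_n/\mathcal A_{n-1}$. It is exact, and it kills no nonzero object by Lemma 5.3. So it is faithful and reflects isomorphisms. By Lemma 5.2, every subobject of $\bar\omega X$ equals $\bar\omega X'$ for some $X'\subset X$.

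Let $u:\bar\omega X_1\to\bar\omega X_2$ be a morphism. Its graph is $\bar\omega\Gamma$ for some $\Gamma\subset X_1\oplus X_2$. The projection $\mathrm{pr}_1:\Gamma\to X_1$ is an isomorphism, because its image under $\bar\omega$ is one. So $u=\bar\omega(\mathrm{pr}_2\mathrm{pr}_1^{-1})$, and $\bar\omega$ is full.

The essential image of $\bar\omega$ is closed under finite sums and subquotients. By Lemma 5.1, it contains every $P_Y/I_Z^tP_Y$ with $\operatorname{rank}Z\le n$. By Lemma 5.6, $\bar\omega$ is therefore an equivalence.

To pass to locally finite objects, we use these standard facts about a locally noetherian Grothendieck category $\mathcal G$ [Gab, Chapters II and III].

* A Serre subcategory $\mathcal S$ of its noetherian objects generates a localizing subcategory $\overline{\mathcal S}$, whose noetherian objects are those of $\mathcal S$.
* The quotient $\mathcal G/\overline{\mathcal S}$ is locally noetherian, with noetherian objects $\mathrm{noeth}(\mathcal G)/\mathcal S$.
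* The category $\mathcal G$ is the ind-completion of $\mathrm{noeth}(\mathcal G)$.

Assume inductively that $\mathcal K_{n-1}=\overline{\mathcal A}_{n-1}$. A simple object modulo $\mathcal K_{n-1}$ is then represented by a noetherian $M$. Any descending chain in $M$ has at most one factor outside $\mathcal A_{n-1}$, so $M\in\mathcal A_n$ by Proposition 5.5. Conversely, the objects of $\mathcal A_n$ have finite length modulo $\mathcal A_{n-1}$. Thus $\mathcal K_n=\overline{\mathcal A}_n$.

Since $\omega_n$ preserves colimits, the equivalence $\bar\omega$ extends to the one asserted. Proposition 3.3 identifies the simple objects. ∎

## 6. Applications

### 6.1. Proof of Theorem C

By (3), $\mathrm{Mix}_{V,D,\eta}$ corresponds to a functor $M$ on $\mathcal C$ with the following description. The space $M(W)$ has as basis the pairs $(f,h)$, with $f:V\to W$ linear, $h\in\mathrm{Iso}(D,D_W)$ and $\beta(fv,hd)=\eta(v\otimes d)$.

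Such a pair is a morphism of marked spaces $V\oplus D\to W$. It is specified by its kernel $N\in\mathcal N$, its image $B$, and an isomorphism $A_N\to B$. Filtering by the rank of $B$ gives the factors
$$\bigoplus_{N\in\mathcal N,\ \dim N=\dim V-m}\Omega(A_N,k\mathrm{Aut}(A_N),k),\qquad0\le m\le\dim V.$$

The functor $\Omega(A,T,S)$ is exact in $T$, because $k[\mathrm{Iso}(A,B)]$ is free over $k\mathrm{Aut}(A)$. Composition series of the regular modules, together with Theorem B(2), now give (2). The largest rank is $\dim V$, attained at $N=0$. This gives (1).

For (3), the multiplicity of a simple functor can be computed at any object where that functor is nonzero. It is therefore additive along filtrations that are finite at each object.

The group $\mathrm{Hom}(V,K_W)$ acts freely on the basis of $M(W)$. Since $\pi$ is onto, there is exactly one orbit for each $h$. The associated graded of the augmentation filtration is canonically
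$$k[\mathrm{Iso}(D,D_W)]\otimes\mathrm{gr}\,k[\mathrm{Hom}(V,K_W)],$$
because translations act trivially on the graded pieces. This does not depend on $\eta$. So we may assume $\eta=0$, in which case $M(W)=k[\mathrm{Iso}(D,D_W)]\otimes k[\mathrm{Hom}(V,K_W)]$.

Now $K_W\cap D_W=\mathrm{rad}\,D_W$. Filter by the augmentation ideal of the subgroup $\mathrm{Hom}(V,\mathrm{rad}\,D_W)$. The associated graded is
$$k[\mathrm{Iso}(D,D_W)]\otimes\mathrm{gr}\,k[\mathrm{Hom}(V,\mathrm{rad}\,D_W)]\otimes P_V(U(W,D_W)).$$
On the summand indexed by $h$, use $h$ to identify $\mathrm{rad}\,D_W$ with $\mathrm{rad}\,D$. The middle factor becomes constant of dimension $q^{r\dim V}$. We obtain $q^{r\dim V}$ copies of $\Omega(D,kO(D),P_V)$. Exactness of $\Omega(D,-,-)$ in both variables and Proposition 3.3 give the formula. ∎

### 6.2. Vespa's theorem as a special case

Take $k=V=\mathbb F_2$, $D=\langle x\rangle$ with $Q(x)=\alpha$, and $\eta\ne0$. Then $\mathcal N=\{0\}$ and $\mathrm{Aut}(A_0)=\mathbb Z/2$. Theorem C gives the exact sequence
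$$0\to\Sigma\to\mathrm{Mix}_{\alpha,1}\to\Sigma\to0,\qquad\Sigma=\Omega(A_0,k,k)=\Sigma_{\alpha,1}.$$

A basis of $\Sigma(W)$ is the affine space $\{w\in W/D_W:\beta(w,x)=1\}$ under $U=K_W/D_W$. Its translations are induced by the automorphisms $w\mapsto w+\beta(w,x)u$, for $u\in K_W$. So every subfunctor of $\Sigma$ is a $k[U]$-submodule at each object.

Let $I$ be the augmentation ideal of $k[U]$. The factor $I^d\Sigma/I^{d+1}\Sigma=\Omega(D,k,\Lambda^d)$ is simple. Wedging with $x$ identifies it with $L_\alpha^{d+1}$.

If $0\ne G\subset\Sigma$, take $d$ maximal with $G\subset I^d\Sigma$. Then $G+I^{d+1}\Sigma=I^d\Sigma$, so $G=I^d\Sigma$ by Nakayama's lemma. Thus $\Sigma$ is uniserial, which recovers the main theorem of [V2].

Uniseriality cannot extend to higher rank. Let $M$ be finitely generated and uniserial, with filtration $(M_t)$ as in Lemma 3.2(2). A nonzero subfunctor is not contained in every $M_t$, so it contains one of them and has finite colength. Hence $\mathrm{Kdim}\,M\le1$. By Theorem C(1), a mixed functor with $\dim V\ge2$ has no finite filtration with uniserial factors.

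### 6.3. Proof of Theorem D

The classification is Proposition 3.3 for $n=0$, since marked spaces of rank zero are quadratic spaces.

Let $L=\Omega(D,T,S)$ be simple. The module $T$ embeds in $kO(D)$. So $L$ embeds in the functor
$$W\mapsto k[\mathrm{Iso}(D,D_W)]\otimes S(K_W/\mathrm{rad}\,D_W).$$

Choose a basis $x_1,\dots,x_r$ of $\mathrm{rad}\,D$. Each $h\in\mathrm{Iso}(D,D_W)$ gives an injective linear map
$$j_h:K_W/\mathrm{rad}\,D_W\to\Lambda^{r+1}W,\qquad u\mapsto hx_1\wedge\dots\wedge hx_r\wedge u.$$
These maps satisfy $\Lambda^{r+1}(f)\,j_h=j_{fh}\,U(f)$. Each $S(j_h)$ is injective because $j_h$ splits. So $[h]\otimes z\mapsto S(j_h)z\otimes[h]$ is a natural injection, and by (3) we obtain
$$L\hookrightarrow\iota(S\circ\Lambda^{r+1})\otimes\kappa(iso_D).$$

The functor $S\circ\Lambda^{r+1}$ is finite. The target therefore has a finite filtration with factors $\iota(S')\otimes\kappa(T')$, where $S'$ and $T'$ are simple. A simple subobject embeds in one of the factors.

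For $k=\mathbb F_2$, the functors $\kappa(T')$ are the composition factors of $\kappa(iso_D)$. By [V1] they are images under $\kappa$ of simple objects of $\mathcal F_{iso}$, as the conjecture requires. ∎

### 6.4. Proof of Corollary E

All our constructions respect the decomposition according to $D$. For $D=0$, the category $\mathrm{Fun}(\mathcal C_n)$ is Djament's $\mathcal F_{\mathcal Gr,n}$, and $\omega_n$ is his functor. So Theorem B(3) proves the extremely strong conjecture. Theorem C(1) shows that $P_{k^n}$ is noetherian of Krull dimension $n$, which is the strong conjecture.

For $T,S$ simple, let $h_S$ be the polynomial with $h_S(e)=\dim S(k^e)$ for $e\ge0$. For every $d\ge0$,
$$\dim\Omega(k^n,T,S)(k^d)=\dim T\cdot h_S(d-n)\prod_{i=0}^{n-1}\frac{q^d-q^i}{q^n-q^i},$$
both sides being zero when $d<n$. This is a polynomial in $d$ and $q^d$.

Let $F$ be finitely generated of Krull dimension $n$. By Proposition 5.5 and Lemma 5.2, it has a finite filtration with factors of two kinds:

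* objects of $\mathcal A_{n-1}$;
* nonzero subfunctors of some $\Omega(k^n,T,S)$, with quotient in $\mathcal A_{n-1}$.

The existence of $H_F$ follows by induction on $n$. At least one factor is of the second kind, so the two bounds of Lemma 5.3 give $\deg_yH_F=n$. ∎
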